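# Ultrametricity and algebraic decay of overlap correlations in the Edwards-Anderson spin glass with a weak power-law tail

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulations of the three-dimensional Edwards-Anderson model indicate that the overlap correlation function and a three-replica correlation function decay algebraically, and that overlap triangles become isosceles as a power of the lattice size. We prove statements of this kind for Gaussian two-body spin glasses in any dimension $D$ whose variances have an arbitrarily weak tail $r^{-\rho}$, with $D<\rho<2D$. The results hold at every positive temperature, with no added perturbation. The connected overlap correlation, averaged over a box of side $\ell$, is $O(T\ell^{-(D-\rho/2)})$ uniformly in the volume. Triangles of total overlaps are isosceles up to a power of the lattice size. They are ultrametric in the thermodynamic limit, where the three-replica function obeys the same bound as the overlap correlation. The unperturbed nearest-neighbor model is not covered.

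---

How much of the mean-field description of spin glasses survives in finite dimension is still unsettled. Ultrametricity follows from the Ghirlanda-Guerra identities [1], and it holds for the link overlap of the Edwards-Anderson model once generic perturbations are added [2]. These arguments say very little about finite systems [3]. Maiorano, Parisi and Yllanes [4] therefore turned to simulations. They introduced a three-replica correlation function $C_3$ and found that it decays with about the same exponent as the connected overlap correlation. They also found that violations of ultrametricity fall off as a power of the size.

Rigorous work has advanced since then. Read obtained ultrametricity for short-range mixed $p$-spin models whose overlap takes finitely many values [5]. The overlap law is now known for unperturbed even mean-field models [6], and for windows of the Edwards-Anderson model as $D\to\infty$ [7]. For couplings with a power-law tail [8], low-temperature order and fluctuations of the overlap have been proved [9,10]. Reference [9] controls the loss of order from one scale to the next, as we do. We have not compared the intermediate estimates of [9,10] with ours, and they may contain some form of algebraic clustering. Spatial homogeneity of the overlap, and its exponents, have been discussed heuristically in [11,12].

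Here we prove power laws of the type measured in [4]. We know of no earlier power-law finite-size bound on overlap triangles, or on $C_3$, for an unperturbed model in fixed dimension.

We work on the periodic lattice of $V=L^D$ sites, with
$$H=-\sum_{i<j}J_{ij}S_iS_j .$$
The $J_{ij}$ are independent centered Gaussians of variance $\Delta(|i-j|)$, and
$$\Delta(r)\ge\varepsilon r^{-\rho},\qquad D<\rho<2D,\qquad \sum_{i\in\mathbb Z^D\setminus\{0\}}\Delta(|i|)<\infty .\tag{1}$$
An example is the Gaussian nearest-neighbor model in $D=3$ with a tail $\varepsilon r^{-5}$, for any $\varepsilon>0$. We put $\beta=1/T$ and write $\mathbb E$ for the combined thermal and disorder average.

For two replicas, let $q_i=S_i^aS_i^b$. Let $q$ be its average over the lattice, and $q_B$ its average over a cube $B$ of side $\ell$. The connected correlation is $C_q^{\rm c}(r)=\mathbb E\,q_iq_{i+r}-\mathbb E\,q^2$.

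Given three replicas, we label and flip them so that $q^{ab}\ge q^{ac}\ge|q^{bc}|$, breaking ties by a rule that uses only the total overlaps. As in [4], let
$$x_i=q_i^{ac}-q_i^{bc},\qquad x=q^{ac}-q^{bc},\qquad Q_u^2=\mathbb E\,x^2,\qquad C_3(r)=\mathbb E\,x_ix_{i+r}.$$
The triangle is ultrametric and unfrustrated exactly when $x=0$. Its distance from being isosceles is
$$W=\min\big(q^{ab}-q^{ac},\;q^{ac}-|q^{bc}|\big).$$
For a correlation function $C$ we write $C[\ell]=|B|^{-2}\sum_{i,j\in B}C(i-j)$.

**Theorem.** *Assume (1), and let $T>0$.*

*(i) There is $A=A(D,\rho)$ such that, for all $1\le\ell\le L$,*
$$C_q^{\rm c}[\ell]=\mathbb E(q_B-q)^2\le A\,\varepsilon^{-1/2}\,T\,\ell^{-(D-\rho/2)}.\tag{2}$$

*(ii) There are $C,c>0$, independent of $L$, such that*
$$\mathbb E\,W^2\le CL^{-c}.\tag{3}$$
*Moreover, $Q_u^2\to0$ as $L\to\infty$.*

*(iii) $0\le C_3[\ell]\le Q_u^2+6\,C_q^{\rm c}[\ell]$. In particular,*
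$$\limsup_{L\to\infty}C_3[\ell]\le 6A\,\varepsilon^{-1/2}\,T\,\ell^{-(D-\rho/2)}.$$

By translation invariance, $\mathbb E[(q_B-q)^2\mid q=Q]$ is the box average of $C_q(r|Q)-Q^2$, where $C_q(r|Q)$ is the correlation at fixed total overlap. Thus (2) is an averaged form of the decay law used in [4], with $\theta(Q)\ge D-\rho/2$.

The number $D-\rho/2$ is the long-range droplet exponent [13]. It is also the value approached in simulations of the chain with $\rho>4/3$ [14]. At $\ell=1$, Eq. (2) gives $\mathbb E q^2\ge1-A\varepsilon^{-1/2}T$, so the theorem includes an ordered phase.

The proof has two parts. First we compare the free energies of interactions of different ranges, which gives (i). Then we express three-replica averages through local derivatives of the free energy. This lets us compare the model with an explicitly ultrametric one.

Write $K_{ij}=\beta J_{ij}=\sqrt{v_{ij}}\,g_{ij}$, with $g$ standard Gaussian. Until we return to (1), $v$ is any nonnegative translation-invariant array. We use two tools.

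- The first is gauge symmetry: flipping a spin together with the couplings and random fields that touch it preserves all laws.
- The second is the Brascamp-Lieb inequality [15]. Suppose a random vector has density $e^{-\mathcal U}$ with positive definite Hessian, and that $(\partial_e\psi)^2\le\Lambda\,\partial_e^2\mathcal U$ at every point and for every direction $e$. Then $\operatorname{Var}\psi\le\mathbb E\Lambda$.

The following fact is from [7,16]. We include a proof for completeness.

**Lemma 1.** *$\mathbb E\log Z$ is concave in $v$.*

*Proof.* Given a direction $(u_{ij})$, put $U(S,S')=\sum u_{ij}S_iS_jS_i'S_j'$ and $\phi=U(S^1,\cdot)-U(S^2,\cdot)$. Gaussian integration by parts gives
$$\partial_u^2\,\mathbb E\log Z=-\tfrac12\mathbb E\big[U_{12}^2-4U_{12}U_{13}+3U_{12}U_{34}\big]=-\tfrac14\mathbb E\big[\langle\phi;\phi\rangle-2\langle\phi\rangle^2\big],$$
where $\langle\phi;\phi\rangle$ is the thermal variance. Given $S^1,S^2$, the disorder has $\mathcal U=|g|^2/2+2\log Z+\text{linear}$. The gauge transformation by $S^1S^2$ exchanges the two replicas, so $\langle\phi\rangle$ has conditional mean zero. By Cauchy-Schwarz, Brascamp-Lieb applies to $\langle\phi\rangle$ with $\Lambda=\langle\phi;\phi\rangle/2$. ∎

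We next add an auxiliary hierarchical field, following Guerra [17]. Let $k$ be a power of two, $\zeta_n=n/k$, and $0=p_{-1}\le p_0\le\dots\le p_{k-1}$. With independent standard Gaussian vectors $\xi_n\in\mathbb R^V$, put $h_n=\sum_{n'\le n}\sqrt{p_{n'}-p_{n'-1}}\,\xi_{n'}$ and
$$\Phi_{k-1}(g,h)=\log\sum_Se^{-\beta H+h\cdot S}-\frac V2p_{k-1},$$
$$\Phi_{n-1}(g,h)=\frac1{\zeta_n}\log \mathbb E_\xi\,e^{\zeta_n\Phi_n(g,\,h+\sqrt{p_n-p_{n-1}}\,\xi)}.$$
Each $\Phi_n$ is jointly convex in $(g,h)$, by Hölder's inequality. Let $F(v,p)=V^{-1}\mathbb E\,\Phi_0(g,h_0)$, so that $F(v,0)=V^{-1}\mathbb E\log Z$.

Draw $g$ and $\xi_0$. Then draw each $\xi_n$ from its Gaussian law tilted by $e^{\zeta_n(\Phi_n-\Phi_{n-1})}$. Finally, draw $S$ from the Gibbs measure in the field $h_{k-1}$. Relative to the Gaussian law, the joint density is proportional to
$$\exp\Big(-\beta H(S)+h_{k-1}\cdot S-\frac1k\sum_n\Phi_n(g,h_n)\Big).\tag{4}$$
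Until the end of Lemma 3, $\mathbb E$ refers to this law.

Let $\mu_n$ be the law of $S$ given $g,\xi_0,\dots,\xi_n$, and write $\mathbb E_n$ for the corresponding conditional expectation. The mean of $\mu_n$ is the martingale $m_n=\nabla_h\Phi_n$. Let $G_n$ be its covariance matrix and $\chi_n$ the Hessian of $\Phi_n$ in $h$. Then $\chi_{k-1}=G_{k-1}$ and
$$\chi_n=\mathbb E_n\chi_{n+1}+\zeta_{n+1}\operatorname{Cov}_n(m_{n+1}),\qquad G_n=\mathbb E_nG_{n+1}+\operatorname{Cov}_n(m_{n+1}).$$
By downward induction,
$$\zeta_{n+1}G_n\preceq\chi_n\preceq G_n.\tag{5}$$

The numbers $\bar q_n=V^{-1}\mathbb E|m_n|^2\in[0,1]$ are nondecreasing in $n$. We shall need
$$\frac{\partial F}{\partial v_{ij}}=\frac1{2V}\Big[1-\frac1k\sum_n\mathbb E\,\mu_n(S_iS_j)^2\Big],\qquad \frac{\partial F}{\partial p_n}=-\frac{\bar q_n}{2k},\tag{6}$$
$$\frac{\partial\bar q_n}{\partial p_n}\ge\frac1V\mathbb E\operatorname{tr}\chi_n^2-\frac{3V}k .\tag{7}$$
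The first formula follows by integrating $\mathbb E\,g_{ij}S_iS_j$ by parts in (4). For the others, the heat equation gives
$$\partial_{p_n}\Phi_n=-\tfrac12\big(\operatorname{tr}\chi_n+\zeta_{n+1}|m_n|^2\big),\qquad \partial_{p_n}\Phi_{n'}=-\tfrac1{2k}\mathbb E_{n'}|m_n|^2\quad(n'<n).$$
This yields the second formula in (6). Next, $V\bar q_n$ is the Gaussian average of $|m_n|^2\exp(\zeta_n\Phi_n-k^{-1}\sum_{n'<n}\Phi_{n'})$. Differentiating it, and including the Laplacian due to the variance of $h_n$, gives
$$V\frac{\partial\bar q_n}{\partial p_n}=\mathbb E\Big[\operatorname{tr}\chi_n^2-\frac2k\,m_n\!\cdot\!\chi_nm_n-\frac{\zeta_n}{2k}|m_n|^4+\frac{|m_n|^2}{2k^2}\sum_{n'<n}\mathbb E_{n'}|m_n|^2\Big].$$
Since $|m_n|^2\le V$ and $\operatorname{tr}\chi_n\le V$, Eq. (7) follows.

For a cube $B$, let $(\cdot,\cdot)$ and $\|\cdot\|$ be the scalar product and norm averaged over $B$. Let $\hat\chi_n,\hat G_n$ be the restrictions of $\chi_n,G_n$ to $B$, divided by $|B|$. Define
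$$\mathcal V_n=\mathbb E\,\mu_n^{\otimes2}\big[(q_B-\bar q_n)^2\big]\le1,\qquad \mathcal V_B=\frac1k\sum_n\mathcal V_n .$$
Bounding such variances by conditioning on one configuration is a recent method [18–20]. The form given in [20] leads to the power $-1/3$ of the field strength. We need the power $-1/2$, without logarithms.

**Lemma 2.** *If $\mathbb E\operatorname{tr}\hat\chi_n^2\le y$ for all $n$, and $k\ge4/\sqrt y$, then $\mathcal V_B\le C\sqrt y$ with a universal $C$.*

*Proof.* Put $R_n=\|S-m_n\|^2$, which has mean $1-\bar q_n$. Expanding about $m_n$,
$$\mathcal V_n=\operatorname{Var}\|m_n\|^2+2\mathbb E(m_n,\hat G_nm_n)+\mathbb E\operatorname{tr}\hat G_n^2,$$
$$\operatorname{Var}R_n=\operatorname{Var}\|m_n\|^2+4\mathbb E(m_n,\hat G_nm_n).$$
By (5), therefore, $\mathcal V_n\le\operatorname{Var}R_n+y/\zeta_{n+1}^2$.

Let $R_I$ be the average of $R_n$ over a set $I$ of $b$ levels. Its law given $S$ does not depend on $S$, by gauge symmetry. Given $S$, the density (4) has $\partial_e^2\mathcal U=|e|^2+k^{-1}\sum_n\partial_e^2\Phi_n$. Cauchy-Schwarz for the Hessian of $\Phi_n$ gives
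$$(\partial_eR_n)^2\le4\big(S-m_n,\hat\chi_n(S-m_n)\big)\,\partial_e^2\Phi_n.$$
Hence Brascamp-Lieb and (5) imply
$$\operatorname{Var}R_I\le\frac{4k}{b^2}\sum_{n\in I}\mathbb E\operatorname{tr}(\hat\chi_n\hat G_n)\le\frac{4k}{b^2}\sum_{n\in I}\frac y{\zeta_{n+1}}.$$

The sequence $R_n$ is almost decreasing. Indeed, for $n'<n$,
$$R_{n'}-R_n\ge2(S-m_n,m_n-m_{n'}).$$
The mean square of this scalar product is at most
$$\big(\mathbb E\operatorname{tr}\hat G_n^2\big)^{1/2}\big(\mathbb E\|m_n-m_{n'}\|^4\big)^{1/2}\le\frac{2\sqrt{y(\bar q_n-\bar q_{n'})}}{\zeta_{n+1}}.$$

Suppose that $1\le b\le n/2$ and $n+b<k$. Up to these errors, $R_n$ lies between its averages over the $b$ following and the $b$ preceding levels. With $\delta=b/k$ and $\Gamma_n=\bar q_{n+b}-\bar q_{n-b}$, we obtain
$$\mathcal V_n\le C\Big[\frac y{\delta\zeta_n}+\Gamma_n^2+\frac{\sqrt{y\Gamma_n}}{\zeta_n}\Big].\tag{8}$$

Group the levels into ranges $z\le\zeta_n<2z$, where $z=\frac12,\frac14,\dots$ and $z\ge\sqrt y$. The remaining levels contribute at most $2\sqrt y$ to $\mathcal V_B$. Put $\gamma_{1/2}=1$. For smaller $z$, let $\gamma_z$ be the increase of $\bar q$ between $\zeta=z/2$ and $\zeta=3z$. Then $\sum_z\gamma_z\le4$. In the range $z$, choose
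$$b=\Big\lfloor\frac{k\sqrt y}{2(\gamma_z+\sqrt y/z)}\Big\rfloor .$$
This satisfies $1\le b\le kz/2$. The levels with $n+b\ge k$ all lie in the top range and contribute at most $\sqrt y/2$. For the other levels of a range, $\Gamma_n\le\gamma_z$ and $k^{-1}\sum_n\Gamma_n\le2\delta\gamma_z$. By (8) and Cauchy-Schwarz, their contribution is at most
$$C\Big[\frac y\delta+\delta\gamma_z^2+\sqrt{\frac{y\delta\gamma_z}z}\Big]\le C'\sqrt y\,\Big[\gamma_z+\Big(\frac{\sqrt y}z\Big)^{1/2}\Big].$$
Summing over $z$ finishes the proof. ∎

The hypothesis of Lemma 2 is supplied by a finite-volume replicon stability condition (compare [21]).

**Lemma 3.** *Let $s>0$ and $k\ge3Vs+3$. Every minimizer $p$ of*
$$F(v,p)+\frac1{4ks}\sum_np_n^2$$
*satisfies $p_n=s\bar q_n$. For every cube $B$, it also satisfies $\mathcal V_B\le C(s|B|)^{-1/2}$.*

*Proof.* Minimizers exist by (6). Along a maximal run of equal $p_n$, the variables $m_n$ and $\chi_n$ do not depend on $n$. If the common value is positive, we can shift the run in both directions, and (6) gives $p_n=s\bar q_n$. If it is zero, shifting upward gives $\bar q_n=0$.

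Now raise only the last element of a run. The first derivative vanishes, so minimality requires $\partial\bar q_n/\partial p_n\le1/s$. By (7), $V^{-1}\mathbb E\operatorname{tr}\chi_n^2\le2/s$ throughout the run. Translation invariance then gives $\mathbb E\operatorname{tr}\hat\chi_n^2\le2/(s|B|)$, and Lemma 2 applies. ∎

We can now prove (i). Define
$$w^B_{ij}=|B|^{-2}\,\#\{r:\ i,j\in B+r\}\le|B|^{-1},$$
so that
$$\sum_{i<j}w^B_{ij}(1-q_iq_j)=\frac12\sum_r(1-q_{B+r}^2).$$
Fix a nonnegative translation-invariant $v_0$, a number $\lambda>0$, and $k\ge3V\lambda+3$. As in [18], we follow a minimizer along the interpolation. For $0\le t<\lambda$, put
$$\mathcal H_B(t)=\min_p\Big[F(v_0+tw^B,p)+\frac{\sum_np_n^2}{4k(\lambda-t)}\Big].$$
This function is locally Lipschitz and tends to $F(v_0+\lambda w^B,0)$ as $t\to\lambda$. Wherever it is differentiable, its derivative is the partial derivative in $t$ at any minimizer. By (6) and Lemma 3,
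$$\mathcal H_B'(t)=\frac14\Big[1-\frac1k\sum_n(\bar q_n^2+\mathcal V_n)\Big]+\frac1{4k}\sum_n\bar q_n^2=\frac{1-\mathcal V_B}4 .$$
The initial value $\mathcal H_B(0)$ does not depend on $B$. Using $\mathcal V_{B'}\ge0$ and integrating the bound of Lemma 3, we find, for any two cubes,
$$F(v_0+\lambda w^{B'},0)-F(v_0+\lambda w^B,0)\le C\lambda(\lambda|B|)^{-1/2}.\tag{9}$$

Return to the model (1). Let $B$ and $B'$ have sides $\ell$ and $\min(2\ell,L)$, and take
$$\lambda=\lambda_\ell:=\beta^2\varepsilon\,(2\sqrt D\,\ell)^{-\rho}\,\ell^D .$$
Then $v_0=v-\lambda w^{B'}$ is nonnegative. Consider the segment from $v_0+\lambda w^B$ to $v$. By Lemma 1, the derivative of $F$ at its endpoint is at most the total increase (9). That derivative is $\frac\lambda4(\mathbb Eq_B^2-\mathbb Eq_{B'}^2)$. Hence
$$\mathbb Eq_B^2-\mathbb Eq_{B'}^2\le C(\lambda_\ell\,\ell^D)^{-1/2}.$$
Sum this over the sides $\ell,2\ell,4\ell,\dots,L$. The series is geometric because $\rho<2D$. Translation invariance gives $\mathbb E\,q_Bq=\mathbb Eq^2$, and (2) follows.

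To prove (ii), we construct a comparison system. Given $1\le\kappa\le V$, take the minimizer of Lemma 3 with $s=\kappa/V$. Let $\omega_\alpha$, $\alpha\in\mathbb N^{k-1}$, be the normalized weights of the Ruelle cascade with parameters $\zeta_1,\dots,\zeta_{k-1}$. Write $\alpha\wedge\alpha'$ for the length of the common prefix. Let $h^\alpha_i$ be Gaussian fields, independent between sites, with covariance $p_{\alpha\wedge\alpha'}$. Multiply the Boltzmann weight by
$$f(S)=\sum_\alpha\omega_\alpha e^{h^\alpha\cdot S},$$
and denote averages in the resulting system by $\mathbb E^f$. Jensen's inequality, applied in both directions, gives for every $J$
$$0\le Y(J):=\mathbb E_{\omega,h}\log\langle f\rangle\le\kappa/2.\tag{10}$$

We use the following result from [22, Sec. 3]. For two replicas of $(S,\alpha)$, the level $\alpha^1\wedge\alpha^2$ is uniform on $\{0,\dots,k-1\}$. Given that it equals $n$, the pair $(S^1,S^2)$ has law $\mathbb E\mu_n^{\otimes2}$, with $\mu_n$ as defined after (4). Lemma 3, with $B$ the whole lattice, therefore gives
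$$\mathbb E^f\big(q^{12}-\bar q_{\alpha^1\wedge\alpha^2}\big)^2\le C\kappa^{-1/2}.\tag{11}$$
The three numbers $\bar q_{\alpha^a\wedge\alpha^b}$ always form a nonnegative ultrametric triangle.

From here on, constants may depend on $D$, $\Delta$ and $T$. The comparison system inherits clustering:
$$\mathbb E^f(q_B-q)^2\le C_q^{\rm c}[\ell]+C\sqrt{\kappa L^{\rho-2D}}.\tag{12}$$
To see this, put $\lambda=\lambda_\ell$. Let $\Psi(t)$ and $\Psi^f(t)$ be the mean log partition functions for the variances $v+(t^2-1)\lambda w^B$, with $f$ held fixed.

Both are convex in $t$, and $0\le\Psi^f-\Psi\le\kappa/2$. We have $\Psi'(t)=\frac12t\lambda V(1-\mathbb Eq_B^2)$, and likewise for $\Psi^f$. Lemma 1 then gives $\Psi''\le\lambda V/2$. Comparing difference quotients at $t=1\pm\tau$, for $0<\tau\le1$,
$$|\mathbb E^fq_B^2-\mathbb Eq_B^2|\le\frac\kappa{\lambda V\tau}+\frac\tau2.$$
Since $\lambda V\ge cL^{2D-\rho}$, the left side is at most $C\sqrt{\kappa L^{\rho-2D}}$. Applying this to $B$ and to the whole lattice proves (12).

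It remains to pass from the comparison system to the original one. We use three strong bonds to select three replicas. A related use of rare disagreements, produced by a strong field, appears in [7].

Take four consecutive sites $o,o_1,o_2,o_3$ just outside $B$, and put $\iota_a=(1-S_oS_{o_a})/2$. For $I\subseteq\{1,2,3\}$, let $\mathbf 1_I$ be the indicator that $\iota_a=1$ exactly for $a\in I$. In either system, let $\langle\cdot\rangle_0$ be the Gibbs average with the three bonds $oo_a$ removed, and let $\pi=\langle\mathbf 1_\emptyset\rangle_0$.

Let $P$ be a function of $(q_B^{12},q_B^{13},q_B^{23})$ that is invariant under flipping any replica. Define
$$\mathcal L(P)=\sum_{\mathcal P}\frac{(-1)^{|\mathcal P|-1}(|\mathcal P|-1)!}{\pi^{|\mathcal P|}}\Big\langle P\prod_{I\in\mathcal P}\mathbf 1_I(S^I)\Big\rangle_0 .$$
The sum runs over the partitions of $\{1,2,3\}$. Replicas in the same block $I$ are set equal to one configuration $S^I$, and different blocks are sampled independently.

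We need two elementary estimates, valid in both systems:
$$|\mathcal L(P)|\le6\pi^{-3}\sup|P|,\qquad \mathbb P(\pi<e^{-s})\le Ce^{-cs^2}\quad(s\ge0),\tag{13}$$
$$C^{-1}\,\mathbb EP\le\mathbb E\mathcal L(P)\le C\,\mathbb EP.\tag{14}$$
In (14), $P$ is nonnegative and vanishes whenever two replicas coincide.

To prove them, delete the four sites and call the remaining Gibbs average $\langle\cdot\rangle_*$. In the comparison system, $\alpha$ counts as part of the configuration. Let $\Theta$ be the sum of the moduli of the four fields acting on the deleted sites and of the six couplings among them, all in units of $T$. Put $M=\langle e^\Theta\rangle_*$.

For a fixed configuration, these ten variables are Gaussian, have bounded variances, and are independent of $\langle\cdot\rangle_*$. Averaging over them bounds the moments of order $j\ge1$ of $e^\Theta$ and of $M$ by $Ce^{Cj^2}$. Since $\pi\ge1/(8M^2)$, this gives (13).

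On the remaining spins, both $\langle\cdot\rangle$ and $\langle\mathbf 1_I\,\cdot\rangle_0/\pi$ have densities between $e^{-\Theta}/M$ and $e^\Theta M$ relative to $\langle\cdot\rangle_*$. Average first over the couplings and fields touching the deleted sites. By the Hölder and Jensen inequalities, a product of three such densities has mean between two positive constants. For the functions $P$ in (14), only the partition into three blocks contributes. Thus $\mathbb EP$ and $\mathbb E\mathcal L(P)$ are both comparable to $\mathbb E\langle P\rangle_*$, which proves (14).

**Lemma 4.** *Let $P$ be a flip-invariant polynomial. For sufficiently small $\eta>0$, put $\kappa=L^\eta$ and $\ell=\lfloor L^\eta\rfloor$. Then, for large $L$,*
$$|\mathbb E^f\mathcal L(P)-\mathbb E\mathcal L(P)|\le CL^{-c}.$$
*Here $\eta$, $C$ and $c>0$ may depend on $P$.*

*Proof.* The polynomial is a linear combination, with bounded total weight, of products $\prod_{a=1}^3\prod_{j\in X_a}S_j^a$. Each $X_a$ is a list of sites of $B$ of even length. We make each list nonempty by appending one site twice. It suffices to treat one such product, uniformly in the sites. Let $\nu$ be the total length of the three lists.

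To each entry $j$ of $X_a$, attach the derivative
$$\tfrac12\big(\partial/\partial K_{oj}-\partial/\partial K_{o_aj}\big),$$
which inserts $\iota_aS_oS_j$. Let $\mathcal D$ be the product of these $\nu$ derivatives.

Set the three couplings $K_{oo_a}$ equal to $K$, and put $u=e^{-2K}$. Then $\mathcal D\log Z$ is the joint cumulant $\mathcal K(u)$ of the inserted variables, under $\langle\cdot\rangle_0$ reweighted by $u^{\iota_1+\iota_2+\iota_3}$. Its generating function is
$$\log\sum_Iu^{|I|}\Big\langle\mathbf 1_I\exp\sum_{a\in I}\sum_{j\in X_a}t_{a,j}S_oS_j\Big\rangle_0 ,$$
with one variable $t$ for each entry. Expand the logarithm about the term $I=\emptyset$. At order $u^3$, a term involves all three lists only if its sets $I$ partition $\{1,2,3\}$. The factors $S_o$ cancel because the lists have even length. Hence the coefficient of $u^3$ in $\mathcal K(u)$ is $\mathcal L$ of our product.

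We first compare the two systems for real $u$, using averaging over translations in the manner of [23]. Let $\phi$ be a centered function of the couplings among the sites of $B\cup\{o,o_1,o_2,o_3\}$. It has at least $c(L/\ell)^D$ independent translates. The function $Y$ is translation invariant, so (10) and Bessel's inequality give
$$|\mathbb E\,\phi Y|\le C\|\phi\|_2\,\kappa\,(\ell/L)^{D/2}.$$

Let $\mathcal G$ be the conditional expectation of $\mathcal DY$ given the three couplings $K_{oo_a}$. Test $\mathcal G$ against a square-integrable function of those couplings, and integrate $\mathcal D$ by parts. This produces a centered Wick polynomial of degree $\nu$ in the other couplings. By (1), its norm is at most $C\ell^{\nu\rho/2}$. Therefore
$$\|\mathcal G\|_2\le C\ell^{(\nu\rho+D)/2}\kappa L^{-D/2}\le CL^{-D/4},$$
provided $\eta$ is small.

The function $\mathcal G$ and its first derivatives are bounded, being averages of cumulants of bounded variables. If $|\mathcal G(K,K,K)|=\gamma$, then $|\mathcal G|\ge\gamma/2$ on a ball of Gaussian measure at least $c\gamma^3e^{-CK^2}$. Consequently,
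$$|\mathbb E^f\mathcal K(u)-\mathbb E\mathcal K(u)|=|\mathcal G(K,K,K)|\le Ce^{CK^2}L^{-D/10}.\tag{15}$$

Now put $r=e^{-s}$ and
$$\Xi(u)=\mathbb E^f\big[\mathcal K(u);\ \pi\ge r\big]-\mathbb E\big[\mathcal K(u);\ \pi\ge r\big].$$
Suppose $\pi\ge r$ and $|u|\le r/2$. The complex normalization $\langle u^{\sum\iota_a}\rangle_0$ has modulus at least $\pi/2$, while $\langle|u|^{\sum\iota_a}\rangle_0\le3\pi/2$. Thus $\Xi$ is analytic and bounded by $C$ on this disc.

For $u>0$, the cumulant is bounded whatever the value of $\pi$. On the segment $[r/8,r/4]$, Eqs. (13) and (15) therefore give
$$|\Xi|\le Ce^{Cs^2}L^{-D/10}+Ce^{-cs^2}.$$
Choose $s^2$ to be a small multiple of $\log L$. The right side is then at most $CL^{-c}$.

The two-constants theorem [24] now gives $|\Xi|\le CL^{-c\sigma}$ on $|u|\le r/16$. Here $\sigma>0$ is the minimum harmonic measure of the segment as seen from that smaller disc; it does not depend on $r$. By Cauchy's estimate, the coefficient of $u^3$ is at most $Cr^{-3}L^{-c\sigma}$. This is again a negative power of $L$, because $r^{-3}=e^{O(\sqrt{\log L})}$. Finally, (13) removes the restriction $\pi\ge r$ at a cost $Ce^{-cs^2}$. ∎

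We apply this to two functions of a triangle: $x^2$, and the polynomial
$$\Pi=\big[(q^{12})^2-(q^{13})^2\big]^2\,\big[(q^{13})^2-(q^{23})^2\big]^2\,\big[(q^{23})^2-(q^{12})^2\big]^2\ \ge\ W^{12}.$$
Both are nonnegative, flip invariant and Lipschitz. For $x$, note that it is the middle modulus minus the smallest modulus times the sign of $q^{12}q^{13}q^{23}$. Both functions vanish on nonnegative ultrametric triangles, and also when two replicas coincide.

Let $P$ be either function. Replace total overlaps by box overlaps using (2), and apply (14) in both systems. Then return to total overlaps using (12), and apply (11). The result is
$$\mathbb EP(q)\le C\big|\mathbb E\mathcal L(P)-\mathbb E^f\mathcal L(P)\big|+C\Big(\ell^{-(D-\rho/2)}+\sqrt{\kappa L^{\rho-2D}}+\kappa^{-1/2}\Big)^{1/2}.\tag{16}$$

Take $P=\Pi$, and choose $\eta<2D-\rho$ in Lemma 4. Every term in (16) is then a negative power of $L$. Since $\mathbb EW^2\le(\mathbb E\Pi)^{1/6}$, this proves (3).

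For $P=x^2$, approximate $P$ on $[-1,1]^3$ to accuracy $\delta$ by a flip-invariant polynomial. By (13), the first term of (16) changes by at most $C\delta$, with $C$ independent of the polynomial. Lemma 4 then gives $\limsup Q_u^2\le C\delta$. Letting $\delta\to0$ completes the proof of (ii).

For (iii), let $x_B$ be the average of $x_i$ over $B$. The labels and flips depend only on total overlaps, so translation invariance gives
$$C_3[\ell]=\mathbb Ex_B^2=Q_u^2+\mathbb E(x_B-x)^2 .$$
Pointwise, $(x_B-x)^2$ is at most twice the sum of $(q_B-q)^2$ over the three pairs of replicas. This proves (iii), and with it the theorem.

Equations (10) and (11) did not use the tail. They also apply to the Gaussian nearest-neighbor model placed in the cascade field. There they give $Q_u^2\le C\kappa^{-1/2}$, while the dimensionless free energy per spin changes by at most $\kappa/2V$. In $D=3$, the choice $\kappa=V/\log V$ yields $Q_u^2\le CL^{-3/2}\sqrt{\log L}$ under this vanishing perturbation.

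In conclusion, an arbitrarily weak tail with $D<\rho<2D$ is enough to prove algebraic decay of the overlap correlation, the same bound for $C_3$, and ultrametricity of the total overlap. Triangles become isosceles at a power-law rate. None of this assumes a picture of the ordered phase.

Several statements suggested by [4] remain unproved. We do not treat the unperturbed nearest-neighbor model, or $\pm J$ couplings. Our correlation bounds are upper bounds on box averages, so they do not show that the two exponents are equal. Finally, the power law (3) concerns the distance from isosceles triangles. Triangles with two equal large overlaps and a smaller third one are shown to disappear, but without a rate, so we have no power law for $Q_u^2$ itself in the unperturbed model.

---

[1] D. Panchenko, Ann. of Math. **177**, 383 (2013).

[2] P. Contucci, E. Mingione and S. Starr, arXiv:1212.5281.

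[3] A. Jagannath, Commun. Pure Appl. Math. **70**, 611 (2017).

[4] A. Maiorano, G. Parisi and D. Yllanes, arXiv:1312.2790.

[5] N. Read, arXiv:2406.13071.

[6] P. M. Aronow and P. Lopatto, arXiv:2609.17442.

[7] P. M. Aronow, P. Lopatto, E. Marinari and G. Parisi, arXiv:2612.47098.

[8] G. Kotliar, P. W. Anderson and D. L. Stein, Phys. Rev. B **27**, 602 (1983).

[9] *Phase transitions in 1D spin glass models with power law interactions with and without a random field*, arXiv:2612.43423. That paper also reports a proof of zero-field order in arbitrary dimension by Okuyama and Ohzeki.

[10] *Replica symmetry breaking in long-range spin glasses: the Dyson hierarchical model and the one-dimensional ring, with and without a random field*, arXiv:2612.47081.

[11] S. Franz and F. L. Toninelli, arXiv:cond-mat/0408270.

[12] S. Franz, G. Parisi and F. Ricci-Tersenghi, arXiv:2602.18399.

[13] D. S. Fisher and D. A. Huse, Phys. Rev. B **38**, 386 (1988).

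[14] S. Jensen, N. Read and A. P. Young, arXiv:2106.13191.

[15] H. J. Brascamp and E. H. Lieb, J. Funct. Anal. **22**, 366 (1976), Theorem 4.1.

[16] H.-B. Chen, F.-H. Ho and V. Issa, arXiv:2610.18744.

[17] F. Guerra, Commun. Math. Phys. **233**, 1 (2003).

[18] P. M. Aronow and P. Lopatto, arXiv:2609.09103.

[19] J. Boursier and J.-C. Mourrat, arXiv:2610.18350.

[20] E. Marinari, J.-C. Mourrat and G. Parisi, arXiv:2612.39737.

[21] A. Auffinger and W.-K. Chen, Probab. Theory Relat. Fields **161**, 817 (2015).

[22] D. Panchenko and M. Talagrand, arXiv:0708.3641.

[23] M. Aizenman and J. Wehr, Commun. Math. Phys. **130**, 489 (1990).

[24] T. Ransford, *Potential Theory in the Complex Plane* (Cambridge University Press, 1995), Sec. 4.3.
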